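\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\nr}[1]{\lVert #1\rVert}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Second-order estimates for the $p$-Laplace system]{Second-order Calder\'on-Zygmund estimates for the $p$-Laplace system in convex domains}
\author{Claude}
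\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{35J47, 35J92, 35B65}
\keywords{Regularity, $p$-Laplace system, Calder\'on-Zygmund theory, convex domains}

\begin{abstract}
We show that solutions to the $p$-Laplace system with right-hand side in $L^q$, $1<q<2$, have stress $|Du|^{p-2}Du$ in $W^{1,q}$. The estimate holds in the interior and, under zero Dirichlet conditions, up to the boundary of any bounded convex domain. It covers all $p>1$ for equations and all $p>4-2\sqrt2$ for systems, that is, the whole range of the $L^2$-theory of \cite{cm18,cm19,bcdm}.
\end{abstract}
\maketitle

\section{Introduction}
This paper deals with maximal $L^q$-regularity, up to the boundary, for the system
\begin{equation}\label{sys}
-\diver a(Du)=f\quad\mbox{in }\Omega,\qquad\qquad a(z):=|z|^{p-2}z,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is a bounded convex domain and $u,f$ take values in $\R^N$, $N\geq 1$. The system prescribes the divergence of the stress $\sigma:=a(Du)$. The basic question of second-order Calder\'on-Zygmund theory is whether this controls all the derivatives of $\sigma$:
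\begin{equation}\label{cz}
f\in L^q\ \Longrightarrow\ D\sigma\in L^q.
\end{equation}
Let us review what is known. For $p=2$, implication \eqref{cz} holds in the interior for all $1<q<\infty$, by the theory of singular integrals. In convex domains with zero boundary values it holds for $1<q\le2$, as proved by Adolfsson \cite{ad} and Fromm \cite{fr} through bounds on the Green function. These arguments are linear, and for $p\neq2$ most of the theory concerns first derivatives. We mention Uhlenbeck's interior theorem \cite{uh}, the potential estimates of Kuusi \& Mingione \cite{km}, and the gradient bounds in convex domains by Cianchi \& Maz'ya \cite{cm14} and Banerjee \& Lewis \cite{bl}. The latter were extended to nonuniformly elliptic systems by B\"ogelein, Duzaar, Marcellini \& Scheven \cite{bdms} and, with borderline data, by De Filippis \& Piccinini \cite{dp}; see \cite{st} for the parabolic case.

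As for \eqref{cz} itself, Cianchi \& Maz'ya settled the case $q=2$, for equations with $p>1$ \cite{cm18} and for systems with $p>3/2$ \cite{cm19}. Balci, Cianchi, Diening \& Maz'ya \cite{bcdm} lowered the vectorial threshold, so that the $L^2$-theory is available, both locally and in convex domains, when
\begin{equation}\label{p}
1<p<\infty\ \mbox{ if }N=1,\qquad\qquad 4-2\sqrt2<p<\infty\ \mbox{ if }N\ge2.
\end{equation}
These proofs integrate a quadratic identity and are therefore tied to $q=2$. For other exponents, the results we know of are either perturbative or stop short of a full derivative. Guarnotta \& Mosconi \cite{gm} obtain \eqref{cz} locally for equations under Cordes type conditions, which force $p$ or $q$ to be close to $2$. Avelin, Kuusi \& Mingione \cite{akm} prove $\sigma\in W^{\theta,1}_{\rm loc}$ for every $\theta<1$, for equations with measure data and $p>2-1/n$. Balci, Diening \& Weimar \cite{bdw} give fractional estimates in the plane.

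Here we prove \eqref{cz} for every $q\in(1,2)$ and every $p$ as in \eqref{p}, for systems as well as for equations, and up to the boundary. As data in $L^q$ need not produce solutions of finite energy, we use approximable solutions, in the manner of \cite{cm19,bcdm}. They include all weak solutions in $W^{1,p}$. In the statement, $r_\Omega$ is the inradius of $\Omega$.

\begin{theorem}\label{t1}
Assume \eqref{p} and $1<q<2$. Let $\Omega$ be a bounded convex domain, $x_0\in\bar\Omega$ and $0<\rr\le r_\Omega/2$. Let $u$ be an approximable solution to \eqref{sys} in $\Omega\cap B_{2\rr}(x_0)$, vanishing on $\partial\Omega\cap B_{2\rr}(x_0)$, with $f\in L^q$. Then $a(Du)\in W^{1,q}(\Omega\cap B_\rr(x_0),\R^{N\times n})$ and
\begin{equation}\label{loc}
\nr{D(a(Du))}_{L^q(\Omega\cap B_\rr(x_0))}\le c\nr{f}_{L^q(\Omega\cap B_{2\rr}(x_0))}+c\rr^{\frac nq-n-1}\nr{a(Du)}_{L^1(\Omega\cap B_{2\rr}(x_0))},
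\end{equation}
where $c\equiv c(n,N,p,q,\diam(\Omega)/r_\Omega)$.
\end{theorem}

Taking for $\Omega$ a large ball, one gets the interior estimate in any open set, with $c\equiv c(n,N,p,q)$.

As in \cite{dp}, we discard the boundary integral by convexity. Both proofs also localize the Bochner identity on level sets, rather than testing it with powers, and only then sum over the levels. In \cite{dp} the level sets are those of $|Du|$. We need to work one derivative higher, on the level sets of a maximal function of $D\sigma$, where no test function is available. We therefore modify $\sigma$ where this maximal function is large, as in Lewis's truncation method \cite{le}. The usual truncation glues together constants. It destroys the boundary condition, and its error can be absorbed only for $q$ close to $2$. We glue instead stresses of local solutions to homogeneous problems. These fields and their differences are all normal to $\partial\Omega$, so convexity gives the right sign both to the glued field and to the interactions between its pieces. The remaining error involves only $L^1$-distances from $\sigma$.

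We show that these distances are small where $f$ is small. This is done by compactness, with the alternative between a degenerate and a nondegenerate regime familiar from $p$-harmonic approximation \cite{dm,km}. In the degenerate regime, a De Giorgi type iteration based on the vectorial truncations of \cite{dhm} shows that the limit has finite energy. The final summation over levels is in the spirit of \cite{cp}. No comparison principle is used.

Theorem \ref{t1} yields the nonlinear, vectorial version of the theorem of Adolfsson and Fromm.

\begin{theorem}\label{t2}
Assume \eqref{p} and $1<q<2$, let $\Omega$ be a bounded convex domain and $f\in L^q(\Omega,\R^N)$. Then \eqref{sys} has an approximable solution vanishing on $\partial\Omega$, and every such solution satisfies
\begin{equation}\label{glob}
c^{-1}\nr{f}_{L^q(\Omega)}\le\nr{a(Du)}_{W^{1,q}(\Omega)}\le c\nr{f}_{L^q(\Omega)},
\end{equation}
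with $c\equiv c(n,N,p,q,\Omega)$.
\end{theorem}

The notions of solution are specified in Section \ref{sol}. Together with \cite{cm18,bcdm}, Theorem \ref{t2} gives \eqref{glob} for $1<q\le2$. Already for $p=2$ this interval cannot be enlarged. The failure at $q=1$ is classical. For $q>2$, the harmonic function $r^{\pi/\vartheta}\sin(\pi\theta/\vartheta)$ is not in $W^{2,q}$ near the vertex of a planar sector whose opening $\vartheta<\pi$ is close to $\pi$. We do not address weak type bounds at $q=1$, nor systems with $p\le4-2\sqrt2$, for which to our knowledge even the case $q=2$ is open.

\section{Preliminaries}
\subsection{Notation}
Condition \eqref{p} is always in force. The letter $c$ denotes constants that may vary at each occurrence. Unless otherwise stated they depend only on $n,N,p,q$ and on the number $L$ of Section \ref{cd}. We write $x=(x',x_n)$, denote by $B'_r$ the balls of $\R^{n-1}$ centered at the origin, and set $B_r^+:=B_r\cap\{x_n>0\}$. We fix
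\[
s:=\frac{1+q}{2}\in(1,q),\qquad K:=n+2,\qquad p':=\frac p{p-1},\qquad n':=\frac n{n-1}.
\]
A \emph{field} is a map $\tau$ with values in $\R^{N\times n}$. Its derivative has entries $(D\tau)^\alpha_{ij}=\partial_j\tau^\alpha_i$, and the divergence acts on rows. The uncentered maximal operator of $\R^n$ is denoted by $M$.

\subsection{Algebraic tools}
Since $a^{-1}(\zeta)=|\zeta|^{p'-2}\zeta$, the usual monotonicity inequalities read, with $y:=|a(z)-a(z')|$,
\begin{equation}\label{mon}
|z-z'|\approx(|a(z)|+y)^{p'-2}y,\qquad\langle a(z)-a(z'),z-z'\rangle\approx y|z-z'|.
\end{equation}
For an $N$-tuple $Z=(Z^\alpha)$ of $n\times n$ matrices we define the quadratic form
\[
\cN(Z):=\sum_{\alpha}\left[\tr(Z^\alpha Z^\alpha)-(\tr Z^\alpha)^2\right].
\]
It vanishes when $Z^\alpha_{ij}=w^\alpha_i\zeta_j$, which we abbreviate as $Z=w\otimes\zeta$. For $\xi\in\R^{N\times n}$ with $|\xi|\le1$, set $\cA_\xi z:=z+(p-2)\langle\xi,z\rangle\xi$. This operator is symmetric, with eigenvalues between $1$ and $p-1$, and $\partial a(\xi)=\cA_\xi$ if $|\xi|=1$. We say that $Z$ is \emph{$\xi$-compatible} if there are symmetric matrices $H^\alpha$ such that $Z_{\cdot j}=\cA_\xi H_{\cdot j}$ for all $j$, that is,
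\[
Z^\alpha_{ij}=H^\alpha_{ij}+(p-2)\xi^\alpha_iy_j,\qquad y_j:=\sum_{\beta,k}\xi^\beta_kH^\beta_{kj}.
\]

\begin{remark}\label{rc}
\emph{On a set of finite measure, let $Z_k\rightharpoonup Z$ in $L^s$ and $\xi_k\to\xi$ in measure. If $Z_k$ is $\xi_k$-compatible a.e., then $Z$ is $\xi$-compatible a.e. Indeed, $\cA_{\xi_k}^{-1}\to\cA_\xi^{-1}$ in $L^d$ for every $d<\infty$.}
\end{remark}

The next lemma is a version of the pointwise inequalities of \cite{cm18,bcdm}. It is the only place where the lower bound on $p$ in \eqref{p} is used.

\begin{lemma}\label{alg}
There is $\gamma\equiv\gamma(N,p)\in(0,1]$ such that every $\xi$-compatible $Z$ satisfies $\cN(Z)\ge\gamma|Z|^2-\sum_\alpha(\tr Z^\alpha)^2$.
\end{lemma}
\begin{proof}
As $|Z|\approx|H|$, we must bound $T:=\sum_\alpha\tr(Z^\alpha Z^\alpha)$ from below by a multiple of $|H|^2$. If $N=1$, this follows from $T=|\cA_\xi^{1/2}H\cA_\xi^{1/2}|^2$. In general,
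\[
T=|H|^2+2(p-2)|y|^2+(p-2)^2|\xi y|^2,
\]
so we may assume $\theta:=2-p>0$ and $y\ne0$. Put $t:=|\xi y|^2/|y|^2$. We have $|y|^2=\sum H^\alpha_{ij}\xi^\alpha_iy_j$, and the symmetric part of $\xi\otimes y$ has squared norm at most $(1+t)|y|^2/2$. Hence $|H|^2\ge2|y|^2/(1+t)$. For $\kappa\in(0,1)$ we get
\[
T-\kappa|H|^2\ge\Big(\frac{2(1-\kappa)}{1+t}+\theta^2(1+t)-\theta^2-2\theta\Big)|y|^2\ge\theta\big(2\sqrt{2(1-\kappa)}-2-\theta\big)|y|^2.
\]
The last term is nonnegative for small $\kappa$, because $\theta<2\sqrt2-2$.
\end{proof}

\subsection{Convex domains}\label{cd}
Given a bounded convex domain $\Omega$, we set $\rr_*:=r_\Omega/2$ and fix $L\ge4\diam(\Omega)/r_\Omega$. For $x\in\bar\Omega$ and $r\le\rr_*$, the convex set $\Omega\cap B_r(x)$ contains a ball of radius $r/L$. Thus the scaled Poincar\'e and trace inequalities hold on it with uniform constants. If $x\in\partial\Omega$, take $x$ as the origin and let $e_n$ point to the center of a largest inscribed ball. Then
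\begin{equation}\label{graph}
\Omega\cap B_{\rr_*}=\{x_n>\varphi(x')\}\cap B_{\rr_*},\qquad\varphi\mbox{ convex on }\R^{n-1},\quad\varphi(0)=0,\quad|D\varphi|\le L.
\end{equation}
Now let $\Omega$ be also smooth, with outer normal $\nu$. A Sobolev field is \emph{normal} if the traces of its rows are parallel to $\nu$, on the part of $\partial\Omega$ where they are defined. A field $\tau\in W^{1,2}(\Omega\cap B)$, with $B$ a ball, is \emph{admissible} if it is normal and
\[
\cN(D\tau)\ge\gamma|D\tau|^2\qquad\mbox{a.e. in }\Omega\cap B.
\]

\begin{lemma}\label{sign}
Let $\Omega$ be smooth, bounded and convex, and $0<r\le\rr_*$. Let $\omega\colon\R^n\to[0,1]$ satisfy $|D\omega|\le1/r$ and vanish outside a convex open set $O$, and let $w\in W^{1,2}(\Omega\cap O)$ be a normal field. Then
\begin{equation}\label{s1}
\int_\Omega\omega^K\cN(Dw)\dx\le c\Big(\int_\Omega\omega^K|Dw|^2\dx\Big)^{\frac12}\Big(\frac1{r^2}\int_\Omega\omega^{K-2}|w|^2\dx\Big)^{\frac12}
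\end{equation}
and, for every $\kappa\in(0,1)$,
\begin{equation}\label{s2}
\frac1{r^2}\int_\Omega\omega^{K-2}|w|^2\dx\le\kappa\int_\Omega\omega^K|Dw|^2\dx+\frac{c(\kappa)}{r^{n+2}}\Big(\int_{\Omega\cap O}|w|\dx\Big)^2.
\end{equation}
\end{lemma}
\begin{proof}
For a smooth field $\tau$ we have $\cN(D\tau)=\diver X$, with $X:=\sum_\alpha(D\tau^\alpha\tau^\alpha-\tau^\alpha\diver\tau^\alpha)$. If $\tau$ is normal, then
\[
X\cdot\nu=-\sum_\alpha(\tau^\alpha\cdot\nu)\diver_{\partial\Omega}\tau^\alpha=-|\tau|^2\diver_{\partial\Omega}\nu\le0
\]
by convexity, cf. \cite[Theorem 3.1.1.1]{gr}. Hence $\int_\Omega\cN(D\tau)\dx\le0$. This extends by density to all normal $\tau\in W^{1,2}(\Omega)$, since $\tau-(\tau\bar\nu)\otimes\bar\nu\in W^{1,2}_0(\Omega)$ for a smooth extension $\bar\nu$ of $\nu$. Choosing $\tau=\omega^{K/2}w$ and recalling that $\cN(w\otimes D\omega)=0$, we obtain \eqref{s1}.

For \eqref{s2}, let $\theta\in(0,1/2)$. By Besicovitch's theorem we cover $\Omega\cap\{\omega>0\}$, with bounded overlap, by balls $B=B_{\theta r\omega(y)}(y)$ centered in this set. On such a ball $\omega\approx\omega(y)$, so Poincar\'e's inequality and $K-2=n$ give
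\[
\frac1{r^2}\int_{\Omega\cap B}\omega^{K-2}|w|^2\dx\le c\theta^2\int_{\Omega\cap B}\omega^K|Dw|^2\dx+\frac c{\theta^nr^{n+2}}\Big(\int_{\Omega\cap B}|w|\dx\Big)^2.
\]
We sum these inequalities and take $\theta$ small.
\end{proof}

\subsection{Weak and approximable solutions}\label{sol}
Let $\Omega$ be a convex open set and $B$ a ball meeting it. By a \emph{weak solution in $\Omega\cap B$} we mean a map $u\in W^{1,p}(B,\R^N)$ that vanishes a.e. in $B\setminus\Omega$ and solves \eqref{sys} in $\Omega\cap B$ in the sense of distributions. The boundary condition is thus part of the definition.

Given $f\in L^q(\Omega\cap B)$, an a.e. approximately differentiable map $u$, with approximate gradient $Du$, is an \emph{approximable solution} if there are weak solutions $u_k$ with bounded data $f_k$ such that, on $\Omega\cap B$,
\begin{equation}\label{appr}
f_k\to f\ \mbox{ in }L^q,\qquad u_k\to u\ \mbox{ a.e.},\qquad a(Du_k)\to a(Du)\ \mbox{ in }L^1.
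\end{equation}
The Dirichlet problem of Theorem \ref{t2} corresponds to a ball $B$ containing $\bar\Omega$.

\begin{remark}
\emph{A weak solution with $f\in L^q$ is approximable. Indeed, dilating $\sigma=a(Du)$ about a point of the convex set $\Omega\cap B$ and mollifying, we find fields $\sigma_k$, smooth on its closure, with $\sigma_k\to\sigma$ in $L^{p'}$ and $f_k:=-\diver\sigma_k\to f$ in $L^q$. By monotonicity, the solutions $u_k\in u+W^{1,p}_0(\Omega\cap B)$ with data $f_k$ converge to $u$ in $W^{1,p}$.}
\end{remark}

Let $u$ be a weak solution with bounded datum, and let $\eta\in C^1_c(B)$ satisfy $0\le\eta\le1$. Let $\psi\colon[0,\infty)\to[0,1]$ be piecewise affine, continuous and nondecreasing, with $\psi(0)=0$. Testing \eqref{sys} with $\eta\psi(|u|)u/|u|$, as in \cite{dhm}, we get
\begin{equation}\label{trunc}
\int_B\eta\min\Big\{\psi'(|u|),\frac{\psi(|u|)}{|u|}\Big\}|Du|^p\dx\le\int_B\psi(|u|)|\sigma||D\eta|\dx+\nr{f}_{L^1(\Omega\cap B)}.
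\end{equation}
We shall also need two standard facts.

\begin{lemma}\label{stab}
Let $u$ be a weak solution in $\Omega\cap B$ with datum $f\in L^\infty(B)$. Let $\Omega_j$ be convex open sets with $\mathbf 1_{\Omega_j}\to\mathbf 1_\Omega$ in $L^1(B)$, and let $\bar h_j\to u$ in $W^{1,p}(B)$, with $\bar h_j=0$ outside $\Omega_j$. Then the weak solutions $h_j\in\bar h_j+W^{1,p}_0(\Omega_j\cap B)$ with datum $f$ converge to $u$ in $W^{1,p}(B)$.
\end{lemma}
\begin{proof}
Set $\mathcal F(w):=\int_B(|Dw|^p/p-f\cdot w)\dx$. Since $\mathcal F(h_j)\le\mathcal F(\bar h_j)\to\mathcal F(u)$, the sequence $h_j$ is bounded in $W^{1,p}(B)$. If $h$ is a weak limit, then $h-u\in W^{1,p}_0(B)$ vanishes outside $\Omega$, so it belongs to $W^{1,p}_0(\Omega\cap B)$ by convexity. As $\mathcal F(h)\le\mathcal F(u)$, uniqueness of minimizers gives $h=u$. Then $\nr{Dh_j}_{L^p}\to\nr{Du}_{L^p}$, and the convergence is strong.
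\end{proof}

\begin{lemma}\label{reg}
Let $\Omega$ be smooth, bounded and convex, and let $u$ be a weak solution in $\Omega\cap B$ with bounded datum. For every ball $\tilde B\Subset B$, the stress $\sigma$ is a normal field in $W^{1,2}(\Omega\cap\tilde B)$. Moreover, $D\sigma$ is $\sigma/|\sigma|$-compatible a.e. on $\{\sigma\neq0\}$, and
\begin{equation}\label{pt}
\cN(D\sigma)\ge\gamma|D\sigma|^2-|f|^2\qquad\mbox{a.e.}
\end{equation}
In particular, if $f=0$ then $\sigma$ is admissible on $\Omega\cap\tilde B$.
\end{lemma}
\begin{proof}
For $\mu>0$, take uniformly bounded $f_\mu\in C^\infty_c(\Omega\cap B)$ converging a.e. to $f$. Let $u_\mu\in u+W^{1,p}_0(\Omega\cap B)$ solve $-\diver\sigma_\mu=f_\mu$, where $\sigma_\mu:=(\mu^2+|Du_\mu|^2)^{(p-2)/2}Du_\mu$. By convergence of the energies, $u_\mu\to u$ in $W^{1,p}$ and $\sigma_\mu\to\sigma$ in $L^{p'}$ as $\mu\to0$.

The maps $u_\mu$ are of class $C^2$ in $\bar\Omega\cap B$. This is the known smoothness of solutions to nondegenerate Uhlenbeck systems up to a smooth boundary portion on which they vanish, see \cite[Section 5]{bdms} and \cite[Section 5.3]{dp}. Thus $\sigma_\mu$ is normal, and $D\sigma_\mu$ is $\xi_\mu$-compatible for $\xi_\mu:=(\mu^2+|Du_\mu|^2)^{-1/2}Du_\mu$. For a cut-off function $\omega$ between $\tilde B$ and $B$, Lemmas \ref{alg} and \ref{sign} give
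\[
\int_\Omega\omega^K|D\sigma_\mu|^2\dx\le c\nr{f_\mu}^2_{L^2}+c(\omega)\nr{\sigma_\mu}_{L^1}^2.
\]
Hence $\sigma_\mu\rightharpoonup\sigma$ in $W^{1,2}(\Omega\cap\tilde B)$, and $\sigma$ is normal. Remark \ref{rc} gives the compatibility. Since $D\sigma=0$ a.e. on $\{\sigma=0\}$, inequality \eqref{pt} follows from Lemma \ref{alg}.
\end{proof}

\section{De Giorgi type iteration and admissible fields}
In this section we approximate the stress in $L^1$ by admissible fields. We first show that limits of solutions with vanishing data have finite energy, although no bound on the energy is assumed along the sequence.

\begin{lemma}\label{dg}
Assume that either $\Omega_j=\R^n$ for all $j$, or $\Omega_j=\{x_n>\varphi_j(x')\}$ with $\varphi_j$ as in \eqref{graph} and $\varphi_j\to\varphi$ locally uniformly. Set $\Omega_\infty:=\R^n$ or $\Omega_\infty:=\{x_n>\varphi(x')\}$, respectively. Let $u_j$ be weak solutions in $\Omega_j\cap B_4$, with bounded data $f_j$ and stresses $\sigma_j$, such that
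\[
\sup_j\nr{\sigma_j}_{W^{1,1}(\Omega_j\cap B_4)}<\infty,\qquad\nr{f_j}_{L^1(\Omega_j\cap B_4)}\to0.
\]
Then, along a subsequence, $\sigma_j\to a(Du)$ in $L^1(B_2)$, where $u\in W^{1,p}(B_2)$ is a weak solution in $\Omega_\infty\cap B_2$ with zero datum.
\end{lemma}
\begin{proof}
Here the constants may depend on the sequence, but not on $j$.

\subsubsection*{Step 1: compactness}
The fields $\sigma_j$ vanish outside $\Omega_j$, and by the trace inequality they are bounded in $BV(B_4)$. We may assume that $\sigma_j\to\sigma$ in $L^1(B_4)$ and a.e., so that $Du_j\to z:=a^{-1}(\sigma)$ a.e. If $\Omega_j=\R^n$, then for a.e. $x,y\in B_4$
\[
|u_j(x)-u_j(y)|^{p-1}\le c\sup_{[x,y]}|\sigma_j|\le c\int_0^1(|\sigma_j|+|D\sigma_j|)(x+t(y-x))\,{\rm d}t.
\]
The right-hand side is bounded in $L^1(B_4\times B_4)$. In this case we can therefore subtract constants from $u_j$ to have $\int_{B_4}|u_j|^{p-1}\dx\le c$. In both cases, for all $t>0$,
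\begin{equation}\label{tight}
\int_{B_3\cap\{|u_j|<t\}}|Du_j|^p\dx\le ct,\qquad|B_3\cap\{|u_j|\ge t\}|\le ct^{1-p}.
\end{equation}
The first bound is \eqref{trunc} with $\psi(y)=\min\{y/t,1\}$. The second is Chebyshev's inequality if $\Omega_j=\R^n$. Otherwise it is Poincar\'e's inequality for $\min\{|u_j|,t\}$, which vanishes on a half ball.

Let $\Theta_t(y):=\vartheta(y/t)y$, where $\vartheta\in C_c^\infty(\R^N)$ equals $1$ on the unit ball. By \eqref{tight}, the maps $\Theta_t(u_j)$ are bounded in $W^{1,p}(B_3)$ for each $t$. Rellich's theorem and the second bound in \eqref{tight} give a subsequence converging a.e. in $B_3$ to a finite map $u$. It vanishes outside $\Omega_\infty$ and satisfies
\begin{equation}\label{lim}
D(\Theta_t(u))=\Theta_t'(u)z,\qquad\int_{B_3\cap\{|u|<t\}}|z|^p\dx\le ct.
\end{equation}

\subsubsection*{Step 2: iteration}
By \eqref{tight} there is $t_0\ge1$ such that $|B_3\cap\{|u_j|\geq t_0\}|\le|B_2|/2$ for all $j$. For $t\ge t_0$ and $2\le r<R\le3$, set
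\[
Y(t,R):=\int_{B_R\cap\{|u|\ge t\}}|\sigma|\dx,\qquad I:=\frac{Y(t,R)}{R-r}.
\]
Inequality \eqref{trunc} with $\psi(y)=\min\{(y-t)_+/(8t),1\}$ gives
\[
\limsup_{j\to\infty}\int_{B_r\cap\{2t<|u_j|<9t\}}|Du_j|^p\dx\le ctI.
\]
We apply the Sobolev-Poincar\'e inequality, with exponents $p$ and $pn'$, to $\min\{(|u_j|-2t)_+,t\}$, which vanishes on half of $B_r$. By Fatou's lemma,
\begin{equation}\label{shell}
\int_{B_r\cap\{2t<|u|<9t\}}|z|^p\dx\le ctI,\qquad|B_r\cap\{|u|\ge4t\}|\le c(t^{1-p}I)^{n'}.
\end{equation}
Since $|\sigma|=|z|^{p-1}$, H\"older's inequality yields, with $\beta:=(n'-1)/p$,
\[
\int_{B_r\cap\{4t\le|u|<8t\}}|\sigma|\dx\le ct^{-(p-1)\beta}I^{1+\beta}.
\]
We replace $t$ by $2^it$ and sum over $i\ge0$. As $Y$ is nonincreasing in $t$, we obtain $Y(4t,r)\le cI^{1+\beta}$. Therefore, for $t_*\ge t_0$, the numbers $Y_k:=Y(4^kt_*,2+2^{-k})$ satisfy
\[
Y_{k+1}\le c_*2^{(1+\beta)k}Y_k^{1+\beta},
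\]
with $c_*$ independent of $t_*$. Let $A:=\max\{16,2^{(1+\beta)/\beta}\}$. Since $\sigma\in L^1$, we can take $t_*$ so large that $c_*AY_0^\beta\le1$. Then $Y_k\le A^{-k}Y_0$ by induction, and the first bound in \eqref{shell} gives
\[
\int_{B_2\cap\{|u|>2t_*\}}|z|^p\dx\le ct_*\sum_{k\ge0}8^kY_k<\infty.
\]
Together with \eqref{lim} this proves $z\in L^p(B_2)$. Letting $t\to\infty$ in the identity in \eqref{lim} and using Poincar\'e's inequality, we get $u\in W^{1,p}(B_2)$ and $Du=z$. Finally, $\diver\sigma=0$ in $\Omega_\infty\cap B_2$ because $f_j\to0$ in $L^1$.
\end{proof}

From now on $\ell:=10(1+L)$.

\begin{proposition}\label{ap}
Let $\Omega$ be smooth, bounded and convex. Assume that either $B_{\ell r}(x)\subset\Omega$, or $x\in\partial\Omega$ and $\ell r\le\rr_*$. Let $u$ be a weak solution in $\Omega\cap B_{\ell r}(x)$ with bounded datum, such that for some $\lambda>0$
\[
\int_{\Omega\cap B_{\ell r}(x)}|D\sigma|^s\dx\le\lambda^sr^n.
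\]
\begin{itemize}
\item[(a)] There is an admissible field $\tau$ on $\Omega\cap B_r(x)$ with $\nr{\sigma-\tau}_{L^1(\Omega\cap B_r(x))}\le c\lambda r^{n+1}$.
\item[(b)] For every $\eps>0$ there is $\delta\equiv\delta(n,N,p,q,L,\eps)>0$ such that, if $\nr{f}_{L^1(\Omega\cap B_{\ell r}(x))}\le\delta\lambda r^n$, then \emph{(a)} holds with $\eps$ in place of $c$.
\end{itemize}
\end{proposition}
\begin{proof}
The system is homogeneous, and admissibility is preserved by scalings and by orthogonal transformations of $\R^n$ and $\R^N$. We may thus assume $x=0$ and $r=\lambda=1$. If $\bar\sigma$ is the mean of $\sigma$ on $\Omega\cap B_\ell$, then
\begin{equation}\label{poi}
\nr{\sigma-\bar\sigma}_{W^{1,s}(\Omega\cap B_\ell)}+\nr{\sigma-\bar\sigma}_{L^1(\partial\Omega\cap B_\ell)}\le c.
\end{equation}

\subsubsection*{Step 1: a large stress flattens the boundary}
Let $0\in\partial\Omega$ and $|\bar\sigma|\ge m_0$, with $m_0$ a large constant. Write $\be$ for the first basis vector of $\R^N$. We claim that, after orthogonal changes of coordinates, there are $m\geq|\bar\sigma|/2$ and a convex function $\varphi$ with $\varphi(0)=0$ such that
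\begin{equation}\label{flat}
\Omega\cap B_4=\{x_n>\varphi(x')\}\cap B_4,\qquad|D\varphi|\le\frac cm,\qquad|\bar\sigma-m\,\be\otimes e_n|\le c.
\end{equation}
Start from the coordinates in \eqref{graph}. Since $\sigma$ is normal, on the boundary we have
\begin{equation}\label{tang}
\sigma(e_k+\partial_k\varphi\,e_n)=0\qquad\mbox{for }k<n.
\end{equation}
With $b:=\bar\sigma e_n$, estimate \eqref{poi} gives $\int_{B'_{10}}|\bar\sigma e_k+\partial_k\varphi\,b|\dx'\le c$. Hence $|\bar\sigma e_k|\le L|b|+c$, and so $|b|\ge|\bar\sigma|/c$ if $m_0$ is large. Taking the scalar product with $b/|b|^2$, we find an affine function $l$ with $\nr{D(\varphi-l)}_{L^1(B'_{10})}\le c/|\bar\sigma|$. As $\varphi-l$ is convex, the same bound holds in $L^\infty(B'_5)$. Therefore $|\nu-\nu(0)|\le c/|\bar\sigma|$ on $\partial\Omega\cap B_4$.

Now rotate $\R^n$ so that $\nu(0)=-e_n$. Redefine $\varphi$ as the supremum of the affine functions whose graphs are tangent to $\partial\Omega$ at points of $B_4$. The nearest point projection onto $\bar\Omega$ maps $B_4$ into itself, so the first assertion in \eqref{flat} holds, with $|D\varphi|\le c/|\bar\sigma|$. Using \eqref{poi} and \eqref{tang} in the new coordinates, we get $|\bar\sigma e_k|\le c$ for $k<n$. It remains to transform $\R^N$ so that $\bar\sigma e_n=m\,\be$ with $m>0$.

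\subsubsection*{Step 2: proof of (a)}
In the interior case take $\tau=\bar\sigma$. In the boundary case with $|\bar\sigma|<m_0$ take $\tau=0$. Otherwise \eqref{flat} holds, and we let $v$ be the harmonic function in $\Omega\cap B_4$ with the boundary values of $x_n-\varphi(x')$. Dirichlet's principle, applied to $v-x_n$, gives $\nr{Dv-e_n}_{L^2}\le c/m$. Moreover $v$ vanishes on $\partial\Omega\cap B_4$ and is smooth up to it. The field $\tau:=m\,\be\otimes Dv$ is thus normal, and $\cN(D\tau)=|D\tau|^2$. The estimate follows from \eqref{poi} and \eqref{flat}.

\subsubsection*{Step 3: the degenerate regime}
If (b) fails, there are $\eps>0$ and normalized data $\Omega_j,u_j,f_j$, with $\nr{f_j}_{L^1}\to0$, such that
\begin{equation}\label{contra}
\nr{\sigma_j-\tau}_{L^1(\Omega_j\cap B_1)}>\eps\qquad\mbox{for every admissible }\tau.
\end{equation}
We pass to subsequences without further mention. All the balls may be assumed of the same type, interior or boundary.

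Suppose first that $\bar\sigma_j$ is bounded. By \eqref{graph} and \eqref{poi}, Lemma \ref{dg} applies and provides a limit $u$. In the interior case $a(Du)$ is admissible on $B_1$ by Lemma \ref{reg}, against \eqref{contra}. In the boundary case, set $\bar h_j(x):=u(x-\kappa_je_n)$ with $\kappa_j:=\nr{\varphi_j-\varphi}_{L^\infty(B'_2)}$. These maps vanish outside $\Omega_j$ and converge to $u$ in $W^{1,p}(B_{3/2})$. Lemma \ref{stab} gives weak solutions $h_j$ in $\Omega_j\cap B_{3/2}$, with zero datum, such that $a(Dh_j)\to a(Du)$ in $L^1$. The fields $a(Dh_j)$ are admissible on $\Omega_j\cap B_1$, which again contradicts \eqref{contra}. Hence $|\bar\sigma_j|\to\infty$.

\subsubsection*{Step 4: linearization}
In the interior case, set $m_j:=|\bar\sigma_j|$, $\xi_j:=\bar\sigma_j/m_j\to\xi$, $\Phi_j:={\rm id}$ and $Q:=B_3$. In the boundary case, use \eqref{flat} and set
\[
\xi_j:=\xi:=\be\otimes e_n,\qquad\Phi_j(x):=(x',x_n-\varphi_j(x')),\qquad Q:=B_3^+.
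\]
Note that $\det D\Phi_j=1$ and $D\Phi_j\to{\rm Id}$ uniformly. By \eqref{poi},
\[
g_j:=(\sigma_j-m_j\xi_j)\circ\Phi_j^{-1}\rightharpoonup g\qquad\mbox{in }W^{1,s}(Q).
\]
Clearly $\diver g=0$. Since $m_j^{-1}\sigma_j\circ\Phi_j^{-1}\to\xi$ in measure, Lemma \ref{reg} and Remark \ref{rc} show that $Dg$ is $\xi$-compatible. This means that the rows of $\cA_\xi^{-1}g$ are curl free. So there is $w\in W^{2,s}(Q,\R^N)$ with
\begin{equation}\label{lin}
g=\cA_\xi Dw,\qquad\diver(\cA_\xi Dw)=0.
\end{equation}
This system is elliptic with constant coefficients, and $g$ is smooth inside $Q$. In the interior case, $\bar\sigma_j+g$ is admissible on $B_1$ by Lemma \ref{alg}, and \eqref{contra} is violated for large $j$.

\subsubsection*{Step 5: the nondegenerate regime at the boundary}
The functions $\phi_j:=m_j\varphi_j$ are convex and equi-Lipschitz. Hence $\phi_j\to\phi$ locally uniformly, and $D\phi_j\to D\phi$ a.e. and boundedly. On $\Gamma:=B'_3\times\{0\}$, condition \eqref{tang} reads
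\[
g_je_k+\partial_k\phi_j\,(\be+m_j^{-1}g_je_n)=0,\qquad k<n.
\]
By compactness of the trace, $\partial_kw=ge_k=-\partial_k\phi\,\be$ on $\Gamma$. After adding a constant to $w$, the map $\tilde w:=w+\phi(x')\be$ vanishes on $\Gamma$.

For the present $\xi$, system \eqref{lin} decouples, and each component of $w$ is harmonic up to a dilation of $x_n$. Its trace on $\Gamma$ is Lipschitz. Subtracting the Poisson integral of a compactly supported Lipschitz extension of the trace, and reflecting oddly, we see that $Dw\in L^d(B_2^+)$ for every $d<\infty$. We fix $d:=\max\{2,p'\}$.

Choose Lipschitz maps $w_j$, vanishing on $\Gamma$, with $w_j\to\tilde w$ in $W^{1,d}(B_2^+)$. By repeating terms we can ensure $\nr{Dw_j}_{L^\infty}=o(m_j)$. On $O_j:=\Phi_j^{-1}(B_2^+)$ define
\[
\bar h_j:=(x_n\be+m_j^{-1}w_j)\circ\Phi_j.
\]
This map vanishes on $\partial\Omega_j$, and $D\bar h_j=\xi+m_j^{-1}G_j\circ\Phi_j$, where
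\[
G_j:=Dw_j-(\be+m_j^{-1}\partial_nw_j)\otimes D\phi_j\to Dw\ \mbox{ in }L^d(B_2^+),\qquad\nr{G_j}_{L^\infty}=o(m_j).
\]
Taylor's formula at $\xi$ gives
\begin{equation}\label{tay}
a(D\bar h_j)=\xi+m_j^{-1}S_j\circ\Phi_j,\qquad S_j\to g\ \mbox{ in }L^d(B_2^+).
\end{equation}
The Piola transform $(g\circ\Phi_j)(D\Phi_j)^{-T}$ is divergence free in $O_j$. So $a(D\bar h_j)$ is the sum of a divergence free field in $L^{p'}$ and a field $E_j$ with $\nr{E_j}_{L^d(O_j)}=o(m_j^{-1})$.

Let $h_j\in\bar h_j+W^{1,p}_0(O_j)$ solve $\diver a(Dh_j)=0$. Then
\[
\int_{O_j}\langle a(D\bar h_j)-a(Dh_j),D\bar h_j-Dh_j\rangle\dx=\int_{O_j}\langle E_j,D\bar h_j-Dh_j\rangle\dx.
\]
Put $y_j:=|a(D\bar h_j)-a(Dh_j)|$. Since $|a(D\bar h_j)|\to1$ uniformly, \eqref{mon} gives
\[
\int_{O_j}(1+y_j)^{p'-2}y_j^2\dx\le c_0\int_{O_j}|E_j|(1+y_j)^{p'-2}y_j\dx.
\]
The contribution of $\{y_j>2c_0|E_j|\}$ can be absorbed on the left. We deduce
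\[
\int_{O_j}\min\{y_j,y_j^2\}\dx\le c\int_{O_j}(|E_j|^2+|E_j|^d)\dx=o(m_j^{-2}),
\]
and thus $\nr{y_j}_{L^1(O_j)}=o(m_j^{-1})$. For large $j$ we have $\Omega_j\cap B_{3/2}\subset O_j$, so $\tau_j:=m_ja(Dh_j)$ is admissible on $\Omega_j\cap B_1$ by Lemma \ref{reg}. Finally, by \eqref{tay},
\[
\nr{\tau_j-\sigma_j}_{L^1(O_j)}\le m_j\nr{y_j}_{L^1(O_j)}+\nr{S_j-g_j}_{L^1(B_2^+)}\to0.
\]
This contradicts \eqref{contra} and proves (b).
\end{proof}

\section{A priori estimates}
Throughout this section $\Omega$ is smooth, bounded and convex, and $u$ is a weak solution with bounded datum. The constants depend on $\Omega$ only through $L$.

\subsection{A Caccioppoli type inequality on level sets}
We normalize by assuming that $0\in\bar\Omega$, $\rr_*\ge1$, and that $u$ is a weak solution in $\Omega\cap B_3$. By Lemma \ref{reg}, $\sigma\in W^{1,2}(\Omega\cap B_2)$. We set
\[
\cM:=\big[M(|D\sigma|^s\mathbf 1_{\Omega\cap B_2})\big]^{1/s},\qquad\tilde f:=|f|\mathbf 1_{\Omega\cap B_2},\qquad\mathfrak m:=\nr{\sigma}_{L^1(\Omega\cap B_2)}.
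\]

\begin{proposition}\label{cac}
For every $\eps\in(0,1)$ there is $\delta\equiv\delta(n,N,p,q,L,\eps)>0$ such that, for all $\lambda>0$,
\begin{align}
\int_{\Omega\cap B_1\cap\{\cM\le\lambda\}}|D\sigma|^2\dx&\le c\int_{\{\cM\le\lambda\}}\tilde f^2\dx+c\eps^2\lambda^2|\{\cM>\lambda\}|\nonumber\\
&\quad+c\lambda^2|\{M\tilde f>\delta\lambda\}|+c\,\mathfrak m^2,\label{cacc}
\end{align}
with $c$ independent of $\eps$ and $\lambda$.
\end{proposition}
\begin{proof}
We cover the open set $U:=\{\cM>\lambda\}$ by balls and replace $\sigma$ by an admissible field on each of them.

\subsubsection*{Step 1: covering}
Set $\Lambda:=4\ell(\ell+2)$ and $r(x):=\Lambda^{-1}\min\{\dist(x,\R^n\setminus U),1\}$. Vitali's lemma gives balls $B^i:=B_{r_i}(x_i)\Subset U$, with $r_i=r(x_i)$, such that the $\frac1{10}B^i$ are disjoint and the $\frac12B^i$ cover $U$. As $r(\cdot)$ is $\Lambda^{-1}$-Lipschitz, intersecting balls have comparable radii and each ball meets at most $c(n)$ others. Define
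\[
\psi_i:=\Big(1-\frac{|x-x_i|}{r_i}\Big)_+,\qquad\zeta_i:=\psi_i\Big(\sum_k\psi_k^K\Big)^{-1/K},\qquad\chi_i:=\zeta_i^K,
\]
with $\zeta_i:=0$ outside $B^i$. Then $|D\zeta_i|\le c/r_i$ and $\sum_i\chi_i=1$ in $U$. Fix $\eta\in C^1_c(B_{3/2})$ with $\mathbf 1_{B_1}\le\eta\le1$ and $|D\eta|\le4$. From now on we keep only the balls that meet $\Omega\cap B_{3/2}$. For these, $B_{\Lambda r_i/4}(x_i)\subset B_2$.

We select an admissible field $\tau_i$ on each $\Omega\cap B^i$, and write $\mathfrak e_i:=\nr{\sigma-\tau_i}_{L^1(\Omega\cap B^i)}$. If $r_i=1/\Lambda$, we take $\tau_i=0$. There are at most $c$ such balls, and for them $\mathfrak e_i\le\mathfrak m$. Otherwise, $\bar B_{\Lambda r_i}(x_i)$ contains a point where $\cM\le\lambda$, so that
\[
\int_{\Omega\cap B_{\Lambda r_i/4}(x_i)}|D\sigma|^s\dx\le c\lambda^sr_i^n.
\]
If $B_{\ell r_i}(x_i)\subset\Omega$, we apply Proposition \ref{ap} on $B^i$. If not, we pick $y\in\partial\Omega\cap B_{\ell r_i}(x_i)$ and apply it on $B_{(\ell+1)r_i}(y)\supset B^i$. In both cases the $\ell$-fold enlarged ball lies in $B_{\Lambda r_i/4}(x_i)$.

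Part (a) always gives $\mathfrak e_i\le c\lambda r_i^{n+1}$. If $B^i$ contains a point where $M\tilde f\le\delta\lambda$, with $\delta$ small in terms of $\eps$, then part (b) allows us to achieve $\mathfrak e_i\le c\eps\lambda r_i^{n+1}$. By bounded overlap,
\begin{equation}\label{S}
\mathcal S:=\mathfrak m^2+\sum_i\frac{\mathfrak e_i^2}{r_i^{n+2}}\le c\eps^2\lambda^2|U|+c\lambda^2|\{M\tilde f>\delta\lambda\}|+c\,\mathfrak m^2.
\end{equation}

\subsubsection*{Step 2: gluing}
Fix a finite set $J$ of indices. For $i\notin J$ we redefine $\tau_i:=\sigma$ and $\mathfrak e_i:=0$, which preserves \eqref{S}. The field
\[
\tau:=\sigma+\sum_{i\in J}\chi_i(\tau_i-\sigma)
\]
is normal and belongs to $W^{1,2}(\Omega\cap B_2)$. Outside $U$ we have $D\tau=D\sigma$. On $\Omega\cap U\cap B_{3/2}$ we have $\tau=\sum_i\chi_i\tau_i$ and $D\tau=Z+R$, where
\[
Z:=\sum_i\chi_iD\tau_i,\qquad R:=\sum_{i,j}\chi_j\,w_{ij}\otimes D\chi_i,\qquad w_{ij}:=\tau_i-\tau_j.
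\]
Double sums run over intersecting balls and have finitely many nonzero terms. Since $\cN$ is a quadratic form and $\sum_i\chi_i=1$,
\begin{equation}\label{quad}
\cN(Z)=\sum_i\chi_i\cN(D\tau_i)-\frac12\sum_{i,j}\chi_i\chi_j\cN(Dw_{ij}).
\end{equation}
Let $\omega_{ij}:=\eta\zeta_i\zeta_j$, so that $|D\omega_{ij}|\le c/r_i$, and introduce the finite quantities
\begin{align*}
\cD&:=\int_{\Omega\setminus U}\eta^K|D\sigma|^2\dx+\sum_i\int_\Omega\eta^K\chi_i|D\tau_i|^2\dx,\\
\cE&:=\int_\Omega\eta^{K-2}|\tau|^2\dx+\sum_{i,j}\frac1{r_i^2}\int_\Omega\omega_{ij}^{K-2}|w_{ij}|^2\dx,\\
F_J&:=\int_{\Omega\setminus U}\eta^K|f|^2\dx+\sum_{i\notin J}\int_\Omega\eta^K\chi_i|f|^2\dx.
\end{align*}
Jensen's inequality and the bound $|D\chi_i|\le c\zeta_i^{K-1}/r_i$ give
\begin{equation}\label{b1}
\int_{\Omega\cap U}\eta^K|Z|^2\dx\le\cD,\qquad\int_{\Omega\cap U}\eta^K|R|^2\dx\le c\,\cE,
\end{equation}
and we also have
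\begin{equation}\label{b2}
\int_\Omega\eta^K|D\tau|^2\dx+\sum_{i,j}\int_\Omega\omega_{ij}^K|Dw_{ij}|^2\dx\le c(\cD+\cE).
\end{equation}
Using admissibility, \eqref{pt} and then \eqref{quad}, we find
\begin{align*}
\gamma\cD-F_J&\le\int_{\Omega\setminus U}\eta^K\cN(D\sigma)\dx+\sum_i\int_\Omega\eta^K\chi_i\cN(D\tau_i)\dx\\
&\le\int_\Omega\eta^K\cN(D\tau)\dx+\frac12\sum_{i,j}\int_\Omega\omega_{ij}^K\cN(Dw_{ij})\dx\\
&\quad+c\int_{\Omega\cap U}\eta^K(|Z||R|+|R|^2)\dx=:\mbox{(I)}+\mbox{(II)}+\mbox{(III)}.
\end{align*}
Here convexity enters. The fields $\tau$ and $w_{ij}$ are normal, so \eqref{s1} applies to (I) and to each term of (II). By \eqref{b1} and \eqref{b2},
\[
\mbox{(I)}+\mbox{(II)}+\mbox{(III)}\le c(\cD+\cE)^{1/2}\cE^{1/2},
\]
and Young's inequality gives
\begin{equation}\label{b3}
\cD+\cE\le cF_J+c\,\cE.
\end{equation}

\subsubsection*{Step 3: conclusion}
We have $\nr{w_{ij}}_{L^1(\Omega\cap B^i\cap B^j)}\le\mathfrak e_i+\mathfrak e_j$. Since $\sum_ir_i^{n+2}\le c$, we also have $\nr{\tau}_{L^1(\Omega\cap B_2)}\le\mathfrak m+\sum_i\mathfrak e_i\le c\,\mathcal S^{1/2}$. Applying \eqref{s2} to each term of $\cE$ and using \eqref{b2}, we get
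\[
\cE\le c\kappa(\cD+\cE)+c(\kappa)\mathcal S.
\]
We insert this in \eqref{b3} and fix $\kappa$ small, independently of $\eps$, to obtain $\cD\le cF_J+c\,\mathcal S$. The left-hand side of \eqref{cacc} is at most $\cD$. As $J$ exhausts the indices, the sum in $F_J$ tends to zero. Thus \eqref{cacc} follows from \eqref{S}.
\end{proof}

\subsection{$W^{1,q}$-bound}
We now sum over the levels.

\begin{proposition}\label{apr}
Estimate \eqref{loc} holds, with $c\equiv c(n,N,p,q,L)$, when $\Omega$ is smooth and $u$ is a weak solution with bounded datum.
\end{proposition}
\begin{proof}
We begin in the normalized setting above. Note that $\tilde f\le\sqrt n\,\cM$ a.e., because $f=-\diver\sigma$. For $t>0$ we use Chebyshev's inequality and \eqref{cacc} with $\lambda=t/\eps$. Since the left-hand side below never exceeds $|B_1|$, this gives
\begin{align*}
|\Omega\cap B_1\cap\{|D\sigma|>t\}|&\le c|\{\cM>t/\eps\}|+\frac c{t^2}\int_{\{\tilde f\le\sqrt nt/\eps\}}\tilde f^2\dx\\
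&\quad+\frac c{\eps^2}|\{M\tilde f>\delta t/\eps\}|+c\min\Big\{1,\frac{\mathfrak m^2}{t^2}\Big\}.
\end{align*}
We multiply by $t^{q-1}$ and integrate over $(0,\infty)$. The second and fourth terms are integrable because $q<2$. For the first and third, we use that $M$ is bounded on $L^{q/s}$ and on $L^q$. After scaling, we obtain
\begin{equation}\label{hole}
\begin{split}
\int_{\Omega\cap B_r(x)}|D\sigma|^q\dx&\le c\eps^q\int_{\Omega\cap B_{2r}(x)}|D\sigma|^q\dx+c(\eps)\int_{\Omega\cap B_{2r}(x)}|f|^q\dx\\
&\quad+cr^{n-(n+1)q}\nr{\sigma}^q_{L^1(\Omega\cap B_{2r}(x))}
\end{split}
\end{equation}
whenever $x\in\bar\Omega$ and $B_{3r}(x)\subset B_{2\rr}(x_0)$.

Let $\rr\le R_1<R_2\le3\rr/2$ and $r:=(R_2-R_1)/4$. Cover $\Omega\cap B_{R_1}(x_0)$ by balls of radius $r$, centered in this set, whose doubles have bounded overlap. We sum \eqref{hole} over these balls and fix $\eps$ small. The function $\Psi(R):=\int_{\Omega\cap B_R(x_0)}|D\sigma|^q\dx$, which is bounded on $[\rr,3\rr/2]$ by Lemma \ref{reg}, then satisfies
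\[
\Psi(R_1)\le\frac12\Psi(R_2)+c\nr{f}^q_{L^q(\Omega\cap B_{2\rr}(x_0))}+\frac{c\nr{\sigma}^q_{L^1(\Omega\cap B_{2\rr}(x_0))}}{(R_2-R_1)^{(n+1)q-n}}.
\]
The standard iteration lemma \cite[Lemma 6.1]{gi} removes the first term on the right and yields \eqref{loc}.
\end{proof}

\section{Approximation scheme}
It remains to remove the smoothness of $\Omega$ and the boundedness of $f$.

\subsection{Approximation of the domain and proof of Theorem \ref{t1}}
Write $B:=B_{2\rr}(x_0)$. First let $u$ be a weak solution with bounded datum, and extend $f$ by zero. Take smooth convex domains $\Omega_j\supset\Omega$ converging to $\Omega$ in the Hausdorff distance, cf. \cite[Section 2.3]{dp}. We have $r_{\Omega_j}\ge r_\Omega$, and $L:=8\diam(\Omega)/r_\Omega$ can be used for all large $j$.

Let $h_j\in u+W^{1,p}_0(\Omega_j\cap B)$ be the weak solution in $\Omega_j\cap B$ with datum $f$. By Lemma \ref{stab}, $a(Dh_j)\to a(Du)$ in $L^1(B)$. By Proposition \ref{apr}, each $h_j$ satisfies \eqref{loc} on $\Omega_j$, with a constant independent of $j$. Since $q>1$, weak compactness and lower semicontinuity give \eqref{loc} for $u$.

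If $u$ is approximable, we apply this to the maps $u_k$ in \eqref{appr} and pass to the limit in the same way. Poincar\'e's inequality then shows that $a(Du)\in W^{1,q}(\Omega\cap B_\rr(x_0))$. \qed

\subsection{Global bounds and proof of Theorem \ref{t2}}
Here the constants may depend on $\Omega$. Let $u\in W^{1,p}_0(\Omega)$ be the solution with a bounded datum $f$. We first recall why
\begin{equation}\label{l1}
\nr{\sigma}_{L^1(\Omega)}\le c\nr{f}_{L^1(\Omega)}.
\end{equation}
By homogeneity we may assume $\nr{f}_{L^1}=1$. Inequality \eqref{trunc}, with $\eta=1$ on $\Omega$, and Sobolev's inequality give
\begin{equation}\label{gt}
\int_{\{|u|<t\}}|Du|^p\dx\le t,\qquad|\{|u|\ge t\}|\le ct^{-(p-1)n'}.
\end{equation}
Hence $|\{|\sigma|>y\}|\le ty^{-p'}+ct^{-(p-1)n'}$. Choosing $t=y^{\theta/(p-1)}$ with $1/n'<\theta<1$ makes both terms integrable at $y=\infty$, which proves \eqref{l1}.

We cover $\bar\Omega$ by finitely many balls of radius $\rr_*$ centered in $\bar\Omega$. Theorem \ref{t1}, \eqref{l1} and Poincar\'e's inequality give the upper bound in \eqref{glob} for bounded data. It passes to every approximable solution by \eqref{appr}. The lower bound follows from $f=-\diver a(Du)$.

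For existence, take bounded $f_k\to f$ in $L^q(\Omega)$ and the corresponding solutions $u_k\in W^{1,p}_0(\Omega)$. By \eqref{glob}, a subsequence of $a(Du_k)$ converges in $L^1(\Omega)$ and a.e. to a field $\sigma$. Using \eqref{gt} as in Step 1 of Lemma \ref{dg}, we may assume that $u_k\to u$ a.e., with $D(\Theta_t(u))=\Theta_t'(u)a^{-1}(\sigma)$ for all $t$. Thus $u$ is a.e. approximately differentiable, $a(Du)=\sigma$, and \eqref{appr} holds. \qed

\begin{thebibliography}{99}
\bibitem{ad} V. Adolfsson, $L^p$-integrability of the second order derivatives of Green potentials in convex domains. \emph{Pacific J. Math.} 159 (1993).
\bibitem{akm} B. Avelin, T. Kuusi, G. Mingione, Nonlinear Calder\'on-Zygmund theory in the limiting case. \emph{Arch. Ration. Mech. Anal.} 227 (2018).
\bibitem{bcdm} A. Kh. Balci, A. Cianchi, L. Diening, V. Maz'ya, A pointwise differential inequality and second-order regularity for nonlinear elliptic systems. \emph{Math. Ann.} 383 (2022).
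\bibitem{bdw} A. Kh. Balci, L. Diening, M. Weimar, Higher order Calder\'on-Zygmund estimates for the $p$-Laplace equation. \emph{J. Differential Equations} 268 (2020).
\bibitem{bl} A. Banerjee, J. L. Lewis, Gradient bounds for $p$-harmonic systems with vanishing Neumann (Dirichlet) data in a convex domain. \emph{Nonlinear Anal.} 100 (2014).
\bibitem{bdms} V. B\"ogelein, F. Duzaar, P. Marcellini, C. Scheven, Boundary regularity for elliptic systems with $p,q$-growth. \emph{J. Math. Pures Appl.} 159 (2022).
\bibitem{cp} L. A. Caffarelli, I. Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form. \emph{Comm. Pure Appl. Math.} 51 (1998).
\bibitem{cm14} A. Cianchi, V. Maz'ya, Global boundedness of the gradient for a class of nonlinear elliptic systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{cm18} A. Cianchi, V. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems. \emph{Arch. Ration. Mech. Anal.} 229 (2018).
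\bibitem{cm19} A. Cianchi, V. Maz'ya, Optimal second-order regularity for the $p$-Laplace system. \emph{J. Math. Pures Appl.} 132 (2019).
\bibitem{dp} C. De Filippis, M. Piccinini, Borderline global regularity for nonuniformly elliptic systems. \emph{Int. Math. Res. Not.} (2023).
\bibitem{dhm} G. Dolzmann, N. Hungerb\"uhler, S. M\"uller, The $p$-harmonic system with measure-valued right hand side. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997).
\bibitem{dm} F. Duzaar, G. Mingione, The $p$-harmonic approximation and the regularity of $p$-harmonic maps. \emph{Calc. Var. Partial Differential Equations} 20 (2004).
\bibitem{fr} S. J. Fromm, Potential space estimates for Green potentials in convex domains. \emph{Proc. Amer. Math. Soc.} 119 (1993).
\bibitem{gi} E. Giusti, \emph{Direct methods in the calculus of variations}. World Scientific (2003).
\bibitem{gr} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}. Pitman (1985).
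\bibitem{gm} U. Guarnotta, S. Mosconi, A general notion of uniform ellipticity and the regularity of the stress field for elliptic equations in divergence form. \emph{Anal. PDE} 16 (2023).
\bibitem{km} T. Kuusi, G. Mingione, Vectorial nonlinear potential theory. \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem{le} J. L. Lewis, On very weak solutions of certain elliptic systems. \emph{Comm. Partial Differential Equations} 18 (1993).
\bibitem{st} M. Strunk, Boundary regularity for parabolic systems with nonstandard $(p,q)$-growth conditions in smooth convex domains. arXiv:2601.16546 (2026).
\bibitem{uh} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems. \emph{Acta Math.} 138 (1977).
\end{thebibliography}
\end{document}
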